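\documentclass[12pt]{article}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[a4paper, hmargin=2.8cm, vmargin={3.2cm, 3.2cm}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Maximum modulus and uniqueness \\ of transcendental entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ and $g$ be entire functions with the same maximum modulus on every circle $|z|=r$.
We prove that {\em if $f$ is transcendental, then $g$ is obtained from $f$ by rotations and, possibly, a reflection}.
This settles the transcendental case of Blumenthal's conjecture (1907). Unless $f'/f$ is rational,
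the small circles alone determine $f$.

For polynomials, we reach the same conclusion when {\em the zeroes of $f$ are simple}, and also when
{\em the two lowest or the two highest terms of $f$ have consecutive degrees}. For the remaining polynomials we leave
the conjecture open. As a by-product, we prove the transcendental case of a conjecture of Evdoridou, Pardo-Sim\'on, and
Sixsmith on the number of maximum curves issuing from the origin.
\end{abstract}

\section{Introduction}

How much of an entire function $f$ can be recovered from its maximum modulus
\[
M_f(r)=\max_{|z|=r}|f(z)|\,?
\]
Rotations do not change $M_f$, and neither does the reflection $f^*(z)=\overline{f(\bar z)}$. We call $f$ and $g$
{\em equivalent} if
\[
g(z)=\Theta f(\omega z) \quad\text{or}\quad g(z)=\Theta f^*(\omega z), \qquad |\Theta|=|\omega|=1.
\]
Blumenthal's conjecture asserts that nothing else is lost: {\em entire functions with the same maximum modulus are equivalent}.
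It is Problem~2.15 in Hayman's collection~\cite{HL}.

The study of $M_f$ and of the curves on which it is attained goes back to Blumenthal~\cite{Blumenthal}, who showed
that they are piecewise analytic. Their behaviour near the origin was described by Hayman~\cite{Hayman51} and, in more
detail, by Evdoridou, Pardo-Sim\'on, and Sixsmith~\cite{EPS}. As for the conjecture itself, Hayman, Tyler, and White~\cite{HTW} proved it
for polynomials with at most four non-zero terms. We know of no earlier work that establishes it for a general class of
transcendental functions.

\medskip
Our first result covers all of them.

\begin{theorem}\label{thm:main1}
Let $f$ be a transcendental entire function, and let $g$ be an entire function with $M_g(r)=M_f(r)$ for all $r>0$.
Then $f$ and $g$ are equivalent.
\end{theorem}

The proof uses only small and large values of $r$. The large ones are needed only when $f=Pe^Q$ with polynomials
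$P$ and $Q$, see Theorem~\ref{thm:main} below.

\medskip
Our starting point is the work of Hadassi and Sodin~\cite{HS} on Carlson's theorem about Taylor series with unimodular
multipliers. Developing an argument of Carlson, they multiply an analytic function by its reflection, so that
information on absolute values becomes information on a holomorphic function. Rigidity then comes from an auxiliary function that has
too many zeroes for its size. In the proof of their second theorem, in a part which they credit to Nazarov,
they also continue the point of maximum modulus to complex values of the radius.

We follow this scheme, though we use none of their estimates. With a suitable parameter $t$, the points $z_1(t)$ and $z_2(t)$ of maximum modulus
of $f$ and $g$ become holomorphic functions, and the equality $M_f=M_g$ turns into
\[
z_1z_1^*=z_2z_2^*\,.
\]
The goal is to show that $z_1/z_2$ or $z_1/z_2^*$ is constant.

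The obstacle is that these four functions are branches of inverses of arbitrary logarithmic derivatives. They may have infinitely
many sheets, and no growth bound is available for counting zeroes. We show that, if neither quotient is constant, then the four functions
live on a {\em compact} Riemann surface. There, the degree replaces the growth bound, and we build a function with more
zeroes than poles. The excess of zeroes comes from the point $t=0$, where all four functions vanish.

Two ingredients have predecessors elsewhere. The curve $A(z)=A^*(w)$, where $A=zf'/f$, and the remark that a small product $zw$ leaves
only finitely many choices for one of its factors, appear in Li's solution~\cite{Li} of Erd\H{o}s' problem on the number of
maximum modulus points. Groups of germs at infinity that preserve a meromorphic function were used for functional equations by Lysenko~\cite{Lysenko}.

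\medskip
Our second result concerns polynomials.

\begin{theorem}\label{thm:main2}
Let $f(z)=z^m(a_0+a_1z+\ldots+a_Nz^N)$, where $N\ge 1$ and $a_0a_N\ne 0$. Suppose that

\smallskip\noindent {\rm (i)\ } either all zeroes of $f$ in $\bC\setminus\{0\}$ are simple,

\smallskip\noindent {\rm (ii)\ } or at least one of the coefficients $a_1$, $a_{N-1}$ is not zero.

\smallskip\noindent Then every entire function $g$ with $M_g=M_f$ is equivalent to $f$.
\end{theorem}

Here we fall short of the full conjecture. By Theorems~\ref{thm:main1} and~\ref{thm:main2}, a counterexample would have to be a polynomial
with a multiple zero outside the origin and with $a_1=a_{N-1}=0$. We do not know whether one exists.

\medskip
The argument also compares two maximum curves of the same function. Let $f$ be non-constant with $f(0)=1$, and let $\mu$ be the
largest integer such that $f$ is a function of $z^\mu$. Near the origin, the set $\{z\colon |f(z)|=M_f(|z|)\}$ consists of finitely many arcs issuing from $0$.
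Evdoridou, Pardo-Sim\'on, and Sixsmith~\cite{EPS} conjectured that their number is always $\mu$ or $2\mu$. They proved this under a genericity
condition on the coefficients, and for polynomials of degree less than four.

\begin{theorem}\label{thm:main3}
Let $f$ be a transcendental entire function or a non-constant polynomial with simple zeroes, and let $f(0)=1$.
Then the number of maximum curves of $f$ issuing from the origin is $\mu$ or $2\mu$.
\end{theorem}

The last section contains two elementary examples. The first shows that in Theorem~\ref{thm:main1} neither the small nor the large radii suffice by
themselves. The second explains why the proof of Theorem~\ref{thm:main2}(i) breaks down for multiple zeroes.

\paragraph{Notation}$\mbox{}$

\begin{itemize}
\item $h^*(z)=\overline{h(\bar z)}$, both for functions and for germs at the origin.
\item $A_f(z)=zf'(z)/f(z)$. The poles of $A_f$ in $\bC$ are simple, and they are the zeroes of $f$ outside the origin.
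\item A {\em maximum point} of $f$ is a point $z\ne 0$ with $|f(z)|=M_f(|z|)$.
\item $h^{\#}=|h'|/(1+|h|^2)$ is the spherical derivative.
\item For a meromorphic function $h$ on a compact Riemann surface, $(h)_0$ and $(h)_\infty$ are its divisors of zeroes and poles,
and $\deg h$ is their common degree.
\item $C$ and $c$ without indices stand for positive constants, not necessarily the same at each occurrence.
\end{itemize}

\section{Transcendental functions}

Most of this section is occupied by the proof of the following local statement.

\begin{theorem}\label{thm:main}
Let $f\not\equiv 0$ and $g$ be entire functions with $M_f(r)=M_g(r)$ for all sufficiently small $r$. If $f'/f$ is not rational, then
$f$ and $g$ are equivalent.
\end{theorem}

If $M_f=M_g$ near $0$, then the lowest terms of the Taylor series of $f$ and $g$ have the same degree, and their coefficients have the same absolute value.
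Dividing by these terms, we may and do assume, here and in Section~\ref{sec:poly}, that
\begin{itemize}
\item $f$ and $g$ are non-constant, $f(0)=g(0)=1$, and $M_f(r)=M_g(r)$ for small $r$.
\end{itemize}

\subsection{The reflection identity}

Let $z$ be a maximum point of $f$. The angular derivative of $\log|f|$ vanishes at $z$, so $A_f(z)$ is real. Comparing $|f|$ with $M_f$ on
the segment $[0,z]$, we see that $A_f(z)$ is at least the left derivative of $\log M_f$ with respect to $\log r$ at $r=|z|$.
Since $\log M_f$ is a strictly increasing convex function of $\log r$, we get $A_f(z)>0$, and
\begin{equation}\label{eq:circles}
\inf_{r\ge 1}\ \sup_{|z|=r}|A_f(z)|>0\,.
\end{equation}

Let $k\ge 1$ be the order of the zero of $A_f$ at the origin. A {\em maximal germ} of $f$ is a holomorphic germ $z(t)$ at $t=0$ such that
$z(0)=0$, $A_f(z(t))=t^k$, and $z(t)$ is a maximum point for all small $t>0$. The first part of the next lemma is classical~\cite{Hayman51}.

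\begin{lemma}\label{lemma:germs}
Near the origin, the set of maximum points of $f$ is the union of the arcs $\{z(t)\colon t>0\}$ over the maximal germs of $f$.
The number $k$ is the same for $f$ and $g$, and any maximal germs $z_1$ of $f$ and $z_2$ of $g$ satisfy $z_1z_1^*=z_2z_2^*$.
\end{lemma}

\noindent{\em Proof}: Choose a conformal germ $\zeta$ with $\zeta(0)=0$ and $A_f(\zeta(t))=t^k$. Small maximum points lie on the $k$ arcs
$\{\zeta(\omega t)\colon t>0\}$, $\omega^k=1$. On each arc, $r=|\zeta(\omega t)|$ extends to a real-analytic function of $t$ with positive derivative at $0$.
So, on each arc, $\log|f|$ is given by a convergent power series in $r$. Two such series either coincide or are strictly ordered for small $r>0$.
This proves the first statement.

Along a maximal germ, $\dd\log f=t^k\,\dd\log z$. Taking the real parts, we get
\begin{equation}\label{eq:slope}
\frac{rM_f'(r)}{M_f(r)}=t^k \qquad\text{for } r=|z(t)|.
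\end{equation}
The left-hand side is comparable to $r^k$, so $M_f$ determines $k$. Then, by~\eqref{eq:slope}, it determines $t$ as a function of $r$.
Hence $|z_1(t)|=|z_2(t)|$ for small $t>0$, and the identity follows. \hfill $\Box$

\medskip
We fix maximal germs $z_1$ of $f$ and $z_2$ of $g$, and put
\[
z_3=z_1^*,\quad z_4=z_2^*, \qquad A_1=A_f,\quad A_2=A_g,\quad A_3=A_1^*,\quad A_4=A_2^*.
\]
The indices are taken modulo $4$. With $s=t^k$, we have
\begin{equation}\label{eq:basic}
A_1(z_1)=A_2(z_2)=A_3(z_3)=A_4(z_4)=s, \qquad z_1z_3=z_2z_4\,.
\end{equation}
Set
\[
u=\frac{z_1}{z_2}=\frac{z_4}{z_3}\,, \qquad v=\frac{z_1}{z_4}=\frac{z_2}{z_3}\,.
\]
Then $z_1/z_3=uv$, and $|u|=|v|=1$ for real $t$. Replacing $g$ by $g^*$ interchanges $z_2$ with $z_4$, and $u$ with $v$.

We call the pair $(z_1,z_2)$ {\em trivial} if $u$ or $v$ is constant. If $u\equiv\omega$, then $|\omega|=1$ and $A_g(z)=A_f(\omega z)$, whence
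$g(z)=f(\omega z)$. If $v$ is constant, the same holds for $g^*$. Thus, {\em if the pair is trivial, then $f$ and $g$ are equivalent}.

\subsection{Analytic continuation}

Regard $z_1,\ldots,z_4$ as holomorphic germs in the variable $s$ at a small positive point. Let $Y$ be the connected Riemann surface, spread
without ramification over the $s$-plane, that consists of all their simultaneous holomorphic continuations. Relations~\eqref{eq:basic} hold on $Y$.

We will use the Gross star theorem~\cite[Chapter~XI]{Nevanlinna}: {\em a holomorphic germ of the inverse of a function meromorphic in $\bC$ continues holomorphically
along almost every ray from its centre}. Applying it to the successive edges of a polygonal line, we obtain the following.
\begin{itemize}
\item[(G)] Given finitely many such inverse germs with a common centre and a path in $\bC$ starting there, one can continue all of them along
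some path that is uniformly as close to the given one as we wish.
\end{itemize}
A holomorphic germ of $A_j^{-1}$ is determined by its value at the centre. So (G) has the following consequence.
\begin{itemize}
\item[(M)] Points $y_1,\ldots,y_m\in Y$ lying over the same $s$ can be moved along a common path so that $y_1$ ends in any prescribed non-empty
open subset of $Y$. Such a move preserves each of the relations $z_j(y_i)=z_j(y_l)$ and $z_j(y_i)\ne z_j(y_l)$.
\end{itemize}

Fix a small $\delta>0$, and let $U_j$ be the component of $\{|A_j|<\delta\}$ that contains the origin. We take $\delta$ so small that $U_j$ is the conformal image of
$\{|t|^k<\delta\}$ under the original germ $z_j(t)$, and that every circle $|z|=r\ge 1$ contains a point where $|A_j|>\delta$. The latter is possible by~\eqref{eq:circles}.
We say that $z_j$ is {\em small} at $y\in Y$ if $z_j(y)\in U_j$. For a given $s$, there are at most $k$ small values of $z_j$.

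\begin{lemma}\label{lemma:small}
If $z_j$ is small at a point of $Y$, then $z_{j-1}$ or $z_{j+1}$ is small at that point.
\end{lemma}

\noindent{\em Proof}: By symmetry, take $j=1$. Suppose that $z_1$ is small at $y$, while $z_2$ and $z_4$ are not. The same is then true on the whole component $Y'$ of
$\{|s|<\delta\}\subset Y$ that contains $y$. So, on $Y'$, we have $|z_1|^k\le C|s|$ and $|z_2|, |z_4|\ge c$. By~\eqref{eq:basic},
\[
|A_3(z_3)|\,|z_3|^k=|s|\,\Bigl|\frac{z_2z_4}{z_1}\Bigr|^k\ge c \qquad\text{on } Y'.
\]

Let $D$ be the component of $\{|A_3|<\delta\}$ that contains $z_3(y)$. The set $z_3(Y')$ is dense in $D$. Indeed, join $z_3(y)$ to any non-critical
point of $A_3$ in $D$ by a path in $D$ avoiding the critical points, and apply (G) to the image of this path under $A_3$.
Therefore, $|A_3(z)|\,|z|^k\ge c$ everywhere in $D$.

Let $h=\log(\delta/|A_3|)$ in $D$, and $h=0$ outside $D$. This function is subharmonic in $\bC$, positive in $D$, and is $O(\log|z|)$ at infinity.
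By the choice of $\delta$, it vanishes somewhere on each circle $|z|=r\ge 1$. This contradicts Wiman's theorem~\cite[Chapter~6]{Hayman89}:
{\em a non-constant subharmonic function $h$ of order less than $\frac12$ satisfies $\limsup_{r\to\infty}\inf_{|z|=r}h(z)=+\infty$}. \hfill $\Box$

\subsection{A counting lemma}

Let
\[
N_{ij}=\sup_{\zeta\in\bC}\ \#\{z_j(y)\colon y\in Y,\ z_i(y)=\zeta\}.
\]
Clearly, $N_{il}\le N_{ij}N_{jl}$. Continuation along complex conjugate paths shows that $N_{ij}=N_{i+2,\,j+2}$.

\begin{lemma}\label{lemma:finite}
After replacing $g$ by $g^*$ if necessary, both $N_{12}$ and $N_{21}$ are finite.
\end{lemma}

\noindent{\em Proof}: By (M) and Lemma~\ref{lemma:small}, any finite subset of $Y$ on which $z_1$ is constant can be moved to a position where, at each of its points,
$z_2$ or $z_4$ is small. Hence,
\begin{itemize}
\item[($*$)] such a set is covered by $k$ sets on which $z_2$ is constant and $k$ sets on which $z_4$ is constant.
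\end{itemize}

Suppose that $N_{12}=N_{14}=\infty$. Take more than $k+2k^2$ points with the same $z_1$ and distinct $z_2$. By ($*$), some $2k+1$ of them have the same $z_4$.
Call a set of $2k+1$ points with the same $z_1$, the same $z_4$, and distinct $z_2$ a {\em cluster}. The union of all clusters is open and, by (M), dense in $Y$.

Now take $2k+1$ points with the same $z_1$ and distinct $z_4$. After a slight common move, each of them belongs to a cluster. From these clusters we choose, one by one,
representatives with distinct $z_2$. We get $2k+1$ points with the same $z_1$, distinct $z_2$, and distinct $z_4$, which contradicts ($*$).

Thus $N_{12}$ or $N_{14}$ is finite, and we may assume that it is $N_{12}$. In the same way, $N_{21}$ or $N_{23}$ is finite. In the second case,
\[
N_{21}\le N_{23}N_{34}N_{41}=N_{23}^2N_{12}<\infty
\]
as well. \hfill $\Box$

\subsection{A compact Riemann surface}

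\begin{lemma}\label{lemma:algebraic}
If the pair $(z_1,z_2)$ is not trivial, then the field $\bC(z_1,z_2,z_3,z_4)$ has transcendence degree one over $\bC$.
\end{lemma}

\noindent{\em Proof}: We may assume that $N_{12}$ and $N_{21}$ are finite. Let $S$ be the irreducible component of the analytic curve
$\{(\zeta_1,\zeta_2)\in\bC^2\colon A_1(\zeta_1)=A_2(\zeta_2)\}$ that contains $(z_1,z_2)(Y)$. Remove from $S$ the discrete set of points at which $\zeta_j$ is a pole or
a critical point of $A_j$ for $j=1$ or $j=2$. The remaining curve $S'$ is connected, and $s$ is a local coordinate on it.
The image of $Y$ is open in $S'$, and it is dense by (G). So finitely many points of $S'$ sharing a coordinate can be brought into this image by a slight common move.
It follows that the two coordinate projections of $S'$ are at most $N_{12}$-to-one and $N_{21}$-to-one.

The area of a complex curve is the sum of the areas of its coordinate projections, counted with multiplicities. Hence, the area of $S$ in the ball of radius $R$ is at most
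$\pi(N_{12}+N_{21})R^2$. By Stoll's theorem~\cite{Stoll}, {\em an analytic curve in $\bC^2$ whose area in the ball of radius $R$ is $O(R^2)$ is algebraic}.

Thus $z_1$ and $z_2$ are algebraically dependent and, by reflection, so are $z_3$ and $z_4$. Since $u=z_1/z_2=z_4/z_3$ is not constant, all four functions
are algebraic over $\bC(u)$. \hfill $\Box$

\medskip
For a non-trivial pair, let $X$ be the compact Riemann surface with the function field $\bC(z_1,z_2,z_3,z_4)$. The original germs define a holomorphic map of a small
$t$-disk into $X$, and all $z_j$ vanish at the image of $t=0$. The operation $*$ induces an antiholomorphic involution $\sigma$ of $X$ with
$z_j\circ\sigma=\overline{z_{j+2}}$. Relations~\eqref{eq:basic} hold on $X$ away from the poles of the $z_j$, and $s$ is meromorphic wherever at least one of the $z_j$ is finite.

If some $A_j$ is transcendental, then $s$ has an essential singularity at every pole of $z_j$. Therefore,
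\begin{equation}\label{eq:dichotomy}
\begin{gathered}
\text{\em either all $A_j$ are rational,}\\
\text{\em or all $A_j$ are transcendental and all $z_j$ have the same set of poles.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lemma:divisors}
{\rm (a)} There are effective divisors $D_0, D_{12}, D_{23}, D_{34}, D_{41}$ on $X$ with disjoint supports such that
\[
(z_j)_0=D_0+D_{j-1,\,j}+D_{j,\,j+1}\,.
\]
All $z_j$ have the same degree $n$. Furthermore, $\deg D_{12}=\deg D_{34}=a$ and $\deg D_{23}=\deg D_{41}=b$, where
\begin{equation}\label{eq:gain}
a+b<n\,.
\end{equation}
At a common zero of $z_i$ and $z_j$, we have $|z_i/z_j|=1$.

\smallskip\noindent{\rm (b)} Suppose that the $A_j$ are rational and take at infinity the same value with the same multiplicity. Then, in the same way,
$(z_j)_\infty=E_0+E_{j-1,\,j}+E_{j,\,j+1}$, where $\deg E_{12}=\deg E_{34}=a'$, $\deg E_{23}=\deg E_{41}=b'$, and $a'+b'\le n$. In this case,
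$\deg u=b+b'$ and $\deg v=a+a'$.
\end{lemma}

\noindent{\em Proof}: Suppose that some $z_j$ vanishes at $x\in X$. Then $s(x)=0$. By~\eqref{eq:circles}, no $A_i$ tends to $0$ at infinity, so no $z_i$ has a pole at $x$.
Each $z_i$ that vanishes at $x$ does so to the order $k^{-1}\operatorname{ord}_x s$. Since $z_1z_3=z_2z_4$, either all four functions vanish at $x$, or exactly two
with adjacent indices. This gives the decomposition.

The involution $\sigma$ interchanges $D_{12}$ with $D_{34}$, and $D_{23}$ with $D_{41}$. So each $z_j$ has degree $n=\deg D_0+a+b$.
The point $t=0$ belongs to $D_0$, which gives~\eqref{eq:gain}. The derivatives of the four original germs at $t=0$ have the same absolute value, and hence so do the leading coefficients of
the $A_j$ at the origin. This gives the last statement in (a).

In (b), the same reasoning applies to the poles, except that $E_0$ may be zero. The divisor of $u$ is
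\begin{equation}\label{eq:div-u}
D_{41}-D_{23}+E_{23}-E_{41},
\end{equation}
so $\deg u=b+b'$. Similarly, $\deg v=a+a'$. \hfill $\Box$

\subsection{Expansions at the poles}

\begin{lemma}\label{lemma:expansion}
Suppose that the pair $(z_1,z_2)$ is not trivial, that all $z_j$ have the same set of poles on $X$, and that $A_1$ has a pole or an essential singularity at infinity.
Then the divisors $(z_j)_\infty$ coincide. Moreover, there exist a positive integer $\la$ and constants $c_1,\ldots,c_4$, not all zero, such that, near every pole,
\begin{equation}\label{eq:expansion}
\log\frac{z_1}{z_j}={\rm const}+c_jz_j^{-\la}-c_1z_1^{-\la}+o\bigl(|z_1|^{-\la}\bigr), \qquad j=2,3,4.
\end{equation}
\end{lemma}

\noindent The point is that $\la$ and the $c_j$ do not depend on the pole.

\medskip\noindent{\em Proof of Lemma~\ref{lemma:expansion}}: We split it into five steps.

\medskip\noindent\underline{A group of germs}:
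Let $\mathcal G$ be the set of germs, as $\Re\xi\to+\infty$, of the form
\[
\phi(\xi)=\kappa\xi+\beta+H(e^{-\xi/p}),
\]
where $\kappa>0$ is rational, $\beta\in\bC$, $p$ is a positive integer, and $H$ is holomorphic near $0$ with $H(0)=0$. These are convergent Puiseux series at infinity
written in the logarithmic coordinate, and they form a group under composition. Put $B_j(\xi)=A_j(e^\xi)$ and
\[
\Gamma=\{\phi\in\mathcal G\colon B_1\circ\phi=B_1\}.
\]
This is a subgroup that contains $\xi\mapsto\xi+2\pi\ii$.

Near a pole, any choice of branches of the logarithms gives a relation $\log z_1=\phi(\log z_j)$ with $\phi\in\mathcal G$. Its coefficient $\kappa$ is the ratio of the orders
of the poles of $z_1$ and $z_j$. Let $\mathcal T_j$ be the set of these germs $\phi$, taken over all poles and all branches. They satisfy $B_1\circ\phi=B_j$, so
\begin{equation}\label{eq:coset}
\phi\circ\psi^{-1}\in\Gamma \qquad\text{for } \phi,\psi\in\mathcal T_j\,.
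\end{equation}

\medskip\noindent\underline{Orders of the poles}:
We claim that $\kappa=1$ for every $\phi\in\Gamma$. This is obvious if $A_1$ has a pole at infinity. Let the singularity be essential, and suppose that $\kappa\ne 1$. Passing to the inverse, we may assume that $\kappa<\kappa'<1$ for some $\kappa'$.
For $\Re\xi\ge T$ with $T$ large, we have
\[
\tfrac12\kappa\Re\xi\le\Re\phi(\xi)\le\kappa'\Re\xi, \qquad B_1^{\#}(\xi)=|\phi'(\xi)|\,B_1^{\#}(\phi(\xi))\le\kappa'B_1^{\#}(\phi(\xi)).
\]
We iterate $\phi$ until the point enters the strip $\frac12\kappa T\le\Re\xi\le T$, where $B_1^{\#}$ is bounded by periodicity. The number of iterations tends to infinity with $\Re\xi$.
Hence $|z|A_1^{\#}(z)\to 0$ as $z\to\infty$. This contradicts Lehto's theorem~\cite{Lehto}: {\em if $A$ is meromorphic near infinity and has an essential singularity there, then
$\limsup_{z\to\infty}|z|A^{\#}(z)\ge\frac12$}.

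By~\eqref{eq:coset}, the ratio of the orders of $z_1$ and $z_j$ is the same at all poles. It equals $1$, since $\deg z_1=\deg z_j$. So the divisors $(z_j)_\infty$ coincide, and
Lemma~\ref{lemma:divisors}(a) gives
\begin{equation}\label{eq:deg-uv}
\deg u=b\ge 1, \qquad \deg v=a\ge 1.
\end{equation}

\medskip\noindent\underline{Parabolic elements}:
We call $\phi\in\Gamma$ {\em parabolic of order $\nu>0$} if
\[
\phi(\xi)=\xi+\gamma e^{-\nu\xi}(1+o(1)), \qquad \gamma\ne 0.
\]
Its inverse has the same form with $-\gamma$ in place of $\gamma$. We will show that {\em if $\Gamma$ contains a parabolic element $\phi$ of order $\nu$, then each of $u$ and $v$
takes at most $2\nu$ values at the poles of $z_1$}.

If $A_1$ has a pole at infinity, there are no parabolic elements. Indeed, in this case $(\log B_1)'$ tends to a positive constant, so $\log B_1$ is injective in a right half-plane, while a parabolic element would preserve $\log B_1$.

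There are none if $f$ has infinitely many zeroes either. The residue $m(\xi)$ of $B_1$ at a pole $\xi$ is the multiplicity of a zero of $f$, that is, a positive integer.
From $B_1\circ\phi=B_1$ we see that $\phi(\xi)$ is also a pole, and that
\[
\frac{m(\phi(\xi))}{m(\xi)}=\phi'(\xi)=1-\nu\eta(\xi)(1+o(1)), \qquad \eta(\xi)=\gamma e^{-\nu\xi}.
\]
So, at every pole with a large real part, $\arg\eta(\xi)$ is close to $0$ or to $\pi$ modulo $2\pi$. Fix such a pole. Replacing $\phi$ by its inverse if needed, we assume that $\arg\eta(\xi)$ is close to $0$.
Then $m(\phi(\xi))<m(\xi)$ and $\Re\phi(\xi)>\Re\xi$. Since $\eta(\phi(\xi))/\eta(\xi)$ is close to $1$, the first alternative holds at the pole $\phi(\xi)$ too.
Iterating, we get an infinite strictly decreasing sequence of positive integers, which is absurd.

In the remaining case, $A_1$ is holomorphic outside a disk and has an essential singularity at infinity. Then $\max_{|z|=r}|A_1(z)|$ strictly increases for large $r$.
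Choose points $e^{\xi_l}$ where this maximum is attained, with $\Re\xi_l\to+\infty$ and $\Im\xi_l\to\theta$. For every $\psi\in\Gamma$ and large $l$, the equality $B_1(\psi(\xi_l))=B_1(\xi_l)$ forces
\[
\Re\psi(\xi_l)\ge\Re\xi_l\,.
\]
Applying this to $\psi(\xi)=\xi+\beta+o(1)$ and to its inverse, we get $\Re\beta=0$. Applying it to $\phi$ and to its inverse, we get $\Re(\gamma e^{-\ii\nu\theta})=0$.
The germ $\psi^{-1}\circ\phi\circ\psi$ is parabolic of order $\nu$ with the coefficient $\gamma e^{-\nu\beta}$, so also $\Re(\gamma e^{-\nu\beta}e^{-\ii\nu\theta})=0$. Thus $e^{-\nu\beta}$ is real and unimodular, that is,
$e^{2\nu\beta}=1$ for every $\psi\in\Gamma$. The choice $\beta=2\pi\ii$ shows that $2\nu$ is an integer, and so $e^\beta$ takes at most $2\nu$ values on $\Gamma$.
By~\eqref{eq:coset}, the ratio of the values of $z_1/z_j$ at two poles is one of these numbers $e^\beta$. This proves the assertion.

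\medskip\noindent\underline{Choice of $\la$}:
Let $\la$ be the largest number such that, near every pole $x$ of $z_1$,
\[
u=u(x)+O(|z_1|^{-\la}), \qquad v=v(x)+O(|z_1|^{-\la}).
\]
It is positive and rational. The sum of the local multiplicities of $u$ at the poles of $z_1$ is at least $\la n$, and the same is true for $v$.
If $\Gamma$ contains a parabolic element of order $\nu$, then the previous step and~\eqref{eq:deg-uv} give $\la n\le 2\nu b$ and $\la n\le 2\nu a$. By~\eqref{eq:gain},
\[
\la n\le\nu(a+b)<\nu n\,.
\]
In particular, {\em $\Gamma$ has no parabolic elements of order $\la$}.

\medskip\noindent\underline{Choice of the constants $c_j$}:
Let $\mathcal G_\la$ be the subgroup of $\mathcal G$ formed by the germs
\[
\phi(\xi)=\xi+\beta_\phi+\gamma_\phi e^{-\la\xi}+o(|e^{-\la\xi}|),
\]
where $\gamma_\phi$ may vanish. It contains $\mathcal T_2$ and $\mathcal T_4$, and also $\mathcal T_3$, because $z_1/z_3=uv$. We have
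\[
\beta_{\phi\circ\psi}=\beta_\phi+\beta_\psi, \qquad \gamma_{\phi\circ\psi}=\gamma_\psi+\gamma_\phi e^{-\la\beta_\psi}.
\]
Let $\Gamma_\la=\Gamma\cap\mathcal G_\la$. By the previous step, $\gamma_\phi$ is determined by $\beta_\phi$ for $\phi\in\Gamma_\la$. Comparing $\phi\circ\psi$ with $\psi\circ\phi$, we get
\[
\gamma_\phi\bigl(1-e^{-\la\beta_\psi}\bigr)=\gamma_\psi\bigl(1-e^{-\la\beta_\phi}\bigr), \qquad \phi,\psi\in\Gamma_\la\,.
\]
We claim that there is a constant $c_1$ such that
\begin{equation}\label{eq:coboundary}
\gamma_\phi=c_1\bigl(1-e^{-\la\beta_\phi}\bigr), \qquad \phi\in\Gamma_\la\,.
\end{equation}
This is clear if $e^{-\la\beta_\psi}\ne 1$ for some $\psi\in\Gamma_\la$. Otherwise, since $\la$ is rational, for each $\phi\in\Gamma_\la$ there is an integer $p\ge 1$ with $p\beta_\phi\in 2\pi\ii\bZ$.
Comparing the $p$-th iterate of $\phi$ with the translation by $p\beta_\phi$, which lies in $\Gamma_\la$, we get $p\gamma_\phi=0$. So~\eqref{eq:coboundary} holds with $c_1=0$.

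Put $L(\xi)=\xi+c_1e^{-\la\xi}$. Then~\eqref{eq:coboundary} says that $L\circ\phi=L+\beta_\phi+o(|e^{-\la\xi}|)$ for $\phi\in\Gamma_\la$. In view of~\eqref{eq:coset}, the coefficient $c_j$ in
\[
L(\phi(\xi))=\xi+{\rm const}+c_je^{-\la\xi}+o(|e^{-\la\xi}|), \qquad \phi\in\mathcal T_j,
\]
does not depend on $\phi$. This is~\eqref{eq:expansion}, at all poles and for all branches of the logarithms. By the maximality of $\la$, some $c_j$, $1\le j\le 4$, is not zero.
Adding $2\pi\ii$ to this $\log z_j$ and keeping the other branches fixed, we get $c_j(e^{-2\pi\ii\la}-1)=0$. Hence $\la$ is an integer. \hfill $\Box$

\subsection{A function with too many zeroes}

\begin{lemma}\label{lemma:zeroes}
The assumptions of Lemma~\ref{lemma:expansion} cannot hold simultaneously.
\end{lemma}

\noindent{\em Proof}: Suppose that they do, and consider the meromorphic function on $X$
\begin{align*}
\Phi&=z_1^\la\bigl(c_1z_1^{-\la}-c_2z_2^{-\la}+c_3z_3^{-\la}-c_4z_4^{-\la}\bigr)\\
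&=c_1-c_2u^\la+c_3u^\la v^\la-c_4v^\la\,.
\end{align*}
We add relations~\eqref{eq:expansion} with $j=2$ and $j=4$, and subtract the one with $j=3$. Since $z_1z_3=z_2z_4$, the left-hand side is constant. So the expression in the
brackets is $o(|z_1|^{-\la})$, and $\Phi$ vanishes at every pole of $z_1$. Near such a pole, $u$ and $v$ differ from constants by $O(|z_1|^{-\la})$, and therefore $\Phi=O(|z_1|^{-\la})$.

Thus $\Phi$ has at least $\la n$ zeroes. By~\eqref{eq:deg-uv}, it has at most $\la(a+b)$ poles. In view of~\eqref{eq:gain}, $\Phi\equiv 0$.

By~\eqref{eq:deg-uv}, none of the divisors $D_{j,\,j+1}$ is zero. At a point of $D_{j,\,j+1}$, only $z_j$ and $z_{j+1}$ vanish, and their quotient is unimodular.
So $\Phi\equiv 0$ yields $|c_j|=|c_{j+1}|$. Hence all $c_j$ have the same non-zero absolute value. Now write the identity $\Phi\equiv 0$ as
\[
c_3v^\la\Bigl(u^\la-\frac{c_4}{c_3}\Bigr)=c_2\Bigl(u^\la-\frac{c_1}{c_2}\Bigr).
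\]
For real $t$, we have $|v|=1$, while $u^\la$ runs over an arc of the unit circle. All points of this arc are equidistant from $c_4/c_3$ and $c_1/c_2$. Since the arc does not lie on a line,
$c_4/c_3=c_1/c_2$. But then $c_3v^\la\equiv c_2$, and the pair is trivial. \hfill $\Box$

\medskip\noindent{\em Proof of Theorem~\ref{thm:main}}: The function $A_1$ is transcendental. If the pair $(z_1,z_2)$ were not trivial, then~\eqref{eq:dichotomy} would
contradict Lemma~\ref{lemma:zeroes}. So every pair of maximal germs is trivial, and $f$ and $g$ are equivalent. \hfill $\Box$

\subsection{Rational logarithmic derivatives}

Now the functions $z_j$ may have different poles. For a non-trivial pair, we denote by $X_{12}$ the compact Riemann surface with the function field $\bC(z_1,z_2)$, and by $d$ the degree of $z_1$ on it.
The natural map $X\to X_{12}$ has degree $n/d$. On a generic fibre of $z_1$ in $X$, the function $z_2$ takes $d$ distinct values, each of them $n/d$ times.

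\begin{lemma}\label{lemma:simple}
Let $A_1$ and $A_2$ be any rational functions that have a simple zero at the origin and do not vanish at infinity. Suppose that their inverse germs at the origin satisfy
$z_1z_1^*=z_2z_2^*$. Then $z_1/z_2$ or $z_1/z_2^*$ is constant.
\end{lemma}

\noindent{\em Proof}: We keep the previous notation, with $k=1$. The $z_j$ are algebraic functions of $s$, so the surface $X$ is defined, and the proof of Lemma~\ref{lemma:divisors}(a) applies unchanged.
Interchanging $z_2$ and $z_4$ if necessary, we assume that $b<n/2$.

Consider the fibre of $z_1$ over a generic point close to $0$. It has $n-b>n/2$ points close to the support of $D_0+D_{12}$. At all of them, $z_2$ is the unique solution of $A_2(z_2)=s$ near the origin.
So $n/d>n/2$, that is, $d=1$. Hence $z_2$ is a rational function of $z_1$. This function has degree one and vanishes at the origin, so
\[
u=\alpha+\beta z_1, \qquad |\alpha|=1.
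\]
If $\beta=0$, we are done. Otherwise, $uu^*=1$ reads $u(\bar\alpha+\bar\beta z_3)=1$, that is, $\bar\alpha\beta z_1+\bar\beta uz_3=0$. Since $uz_3=z_4$, the function $v=z_1/z_4$ is constant. \hfill $\Box$

\medskip
We return to $A_1=A_f$ and $A_2=A_g$.

\begin{lemma}\label{lemma:power}
Suppose that $A_1$ and $A_2$ are rational and have poles of the same order $q\ge 1$ at infinity. If the pair $(z_1,z_2)$ is not trivial, then $f$ and $g$ are functions of $z^q$.
\end{lemma}

\noindent{\em Proof}: For $s$ near infinity, the equation $A_j(\zeta)=s$ has $q$ large solutions. The finite poles of $A_j$ are simple and different from $0$, so the other solutions are holomorphic functions of $1/s$ with non-zero limits.
We use Lemma~\ref{lemma:divisors}(b). Near a point of $E_{12}$, the functions $z_3$ and $z_4$ are bounded. Hence,
\begin{equation}\label{eq:E12}
u=z_4/z_3=H(1/s) \qquad\text{near each point of } E_{12},
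\end{equation}
with $H$ holomorphic and non-zero at the origin. By Lemma~\ref{lemma:zeroes}, the numbers $a'$ and $b'$ are not both zero.

\medskip\noindent\underline{Both $a'$ and $b'$ are positive}: Suppose, for instance, that $b'=0<a'$; the other case follows by passing to $g^*$. Then $z_1$ and $z_2$ have the same poles.
So, for large $z_1$, all $d$ values of $z_2$ are large solutions of $A_2(\zeta)=s$, and $d\le q$. The degree of $u$ on $X_{12}$ equals $bd/n<d\le q$.
On the other hand, by~\eqref{eq:E12}, $u=H(0)+O(|z_1|^{-q})$ near one of the poles of $z_1$, so this degree is at least $q$. This is a contradiction.

\medskip\noindent\underline{Rotational symmetry}: For $x\in X$, consider the set
\[
Z(x)=\bigl\{\zeta\in\bC\colon A_1(\zeta)=A_2(\zeta/u(x))=s(x)\bigr\}.
\]
It consists of the common roots of two polynomials whose coefficients are meromorphic on $X$. So its cardinality is the same for all but finitely many $x$.

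Near a point of $E_{12}$, relation~\eqref{eq:E12} gives
\[
A_2\Bigl(\frac{\zeta}{H(1/A_1(\zeta))}\Bigr)=A_1(\zeta)
\]
for $\zeta=z_1(x)$, that is, for all large $\zeta$. Hence $Z(x)$ contains all $q$ large solutions of $A_1(\zeta)=s(x)$, and the generic cardinality is at least $q$.

Now let $x$ approach a point of $E_{41}$. Then $z_1\to\infty$, $z_2$ stays bounded, and $u\to\infty$. For $\zeta\in Z(x)$, the quotient $\zeta/u(x)$ is bounded away from zero, so $\zeta$ is large.
By the cardinality bound, $Z(x)$ again contains all $q$ large solutions.

Let $\omega=e^{2\pi\ii/q}$, and let $\tau(\zeta)=\omega\zeta+O(1)$ be the germ at infinity with $A_1\circ\tau=A_1$. Its $q$-th iterate is the identity. We have just seen that $\tau(z_1)\in Z(x)$. So
\[
\frac{\tau(z_1)}{u}=z_2\,\frac{\tau(z_1)}{z_1}
\]
is a bounded solution of $A_2(\zeta)=s$. Like $z_2$, it is a holomorphic function of $1/s$. Therefore, $\tau(\zeta)/\zeta$ is a function of $A_1(\zeta)$, and hence is invariant under $\tau$.
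Multiplying its values along an orbit of $\tau$, we get $(\tau(\zeta)/\zeta)^q=1$. Thus $\tau(\zeta)=\omega\zeta$, $A_f(\omega z)=A_f(z)$, and $f(\omega z)=f(z)$.
The same argument with $E_{23}$ in place of $E_{41}$ applies to $g$. \hfill $\Box$

\subsection{End of the proof of Theorem~\ref{thm:main1}}

If the pair $(z_1,z_2)$ is trivial, there is nothing to prove. Otherwise, by~\eqref{eq:dichotomy} and Lemma~\ref{lemma:zeroes}, $A_f$ and $A_g$ are rational. So $f$ and $g$ both have the form $Pe^Q$ with polynomials $P$ and $Q$.
Since $M_f=M_g$, they have the same order $q$, and $q\ge 1$ because $f$ is transcendental. This $q$ is also the order of the poles of $A_f$ and $A_g$ at infinity.
By Lemma~\ref{lemma:power}, $f(z)=F(z^q)$ and $g(z)=G(z^q)$. Here $M_F=M_G$, and $A_F$ and $A_G$ have simple poles at infinity.

The rational functions $1/A_F(1/\zeta)$ and $1/A_G(1/\zeta)$ have a simple zero at the origin and a pole at infinity. Let $\zeta_1(t)$ and $\zeta_2(t)$ be their inverse germs at the origin.
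Since $A_F$ is positive at maximum points, all large maximum points of $F$ lie on the arc $\{1/\zeta_1(t)\colon t>0\}$. This arc meets each large circle once, so near infinity it consists of maximum points. As in~\eqref{eq:slope},
\[
\frac{rM_F'(r)}{M_F(r)}=\frac1t \qquad\text{for } r=\frac1{|\zeta_1(t)|}\,.
\]
The same holds for $G$ and $\zeta_2$. Hence $|\zeta_1(t)|=|\zeta_2(t)|$ for small $t>0$. By Lemma~\ref{lemma:simple}, $\zeta_1/\zeta_2$ or $\zeta_1/\zeta_2^*$ is a unimodular constant.
So $A_G$ or $A_G^*$ is obtained from $A_F$ by a rotation of the variable. Therefore $F$ and $G$ are equivalent, and so are $f$ and $g$. \hfill $\Box$

\section{Proofs of Theorems~\ref{thm:main2} and~\ref{thm:main3}}\label{sec:poly}

In Theorem~\ref{thm:main2}, after our normalization, $f$ and $g$ are polynomials of the same degree $N$ with $f(0)=g(0)=1$. The reciprocal polynomials $\check f(z)=z^Nf(1/z)$ and $\check g(z)=z^Ng(1/z)$
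also have the same maximum modulus, and $A_{\check f}(z)=N-A_f(1/z)$. By Lemma~\ref{lemma:germs}, applied to $\check f/\check f(0)$ and $\check g/\check g(0)$, all $A_j$ take the value $N$ at infinity with the same multiplicity.
So Lemma~\ref{lemma:divisors}(b) is available.

\subsection{Proof of Theorem~\ref{thm:main2}(i)}\label{sec:simple}

Suppose that a pair $(z_1,z_2)$ of maximal germs is not trivial. We have $\deg s=n\deg A_1=n\deg A_2$, and the degrees of $A_1$ and $A_2$ are the numbers of distinct zeroes of $f$ and $g$.
So the zeroes of $g$ are also simple, and $d\le\deg A_2=N$. By Lemma~\ref{lemma:divisors}, $\deg u+\deg v<2n$. Passing to $g^*$ if necessary, we assume that $\deg u=b+b'<n$.

Let $\zeta_1(z),\ldots,\zeta_d(z)$ be the branches of $z_2$ as an algebraic function of $z=z_1$. Our auxiliary function is the norm of $u$, that is, the rational function
\[
W(z)=\prod_{l=1}^d\frac{z}{\zeta_l(z)}\,.
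\]
Its divisor is $d/n$ times the image of the divisor~\eqref{eq:div-u} under $z_1$. The map $z_1$ sends $D_{41}$ to $0$, $E_{41}$ to $\infty$, $D_{23}$ to non-zero points where $A_1=0$, and $E_{23}$ to finite points where $A_1=N$.
No cancellation occurs, so $W$ is not constant. The number of its distinct zeroes and poles in $\bC\setminus\{0\}$ is at most $(b+b')d/n<N$.
Hence $W'/W$ is a sum of at most $N$ simple fractions, and it has at most $N-1$ zeroes in $\bC$.

Now let $z$ approach a zero $\alpha$ of $f$. Then $s=A_1(z)\to\infty$, and each $\zeta_l(z)$ approaches a zero $\alpha_l$ of $g$. Since these zeroes are simple,
\[
\log\frac{z}{\alpha}=\frac1s+O(|s|^{-2}), \qquad \log\frac{\zeta_l(z)}{\alpha_l}=\frac1s+O(|s|^{-2}).
\]
So $z/\zeta_l(z)=\alpha/\alpha_l+O(|z-\alpha|^2)$ for each $l$. Thus $W'/W$ vanishes at all $N$ zeroes of $f$, a contradiction. Hence every pair of maximal germs is trivial. \hfill $\Box$

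\subsection{Proof of Theorem~\ref{thm:main2}(ii)}

If $a_1\ne 0$, then $k=1$, and the pair $(z_1,z_2)$ is trivial by Lemmas~\ref{lemma:germs} and~\ref{lemma:simple}. If $a_{N-1}\ne 0$, the same argument shows that $\check f$ and $\check g$ are equivalent.
Then so are $f$ and $g$. \hfill $\Box$

\subsection{Proof of Theorem~\ref{thm:main3}}

By Lemma~\ref{lemma:germs}, we need to count the maximal germs of $f$. If $z_1$ is one of them, then $\omega z_1$ is a maximal germ exactly when $f(\omega z)=f(z)$, that is, when $\omega^\mu=1$.
So the maximal germs split into classes of $\mu$ mutually proportional ones.

We apply the preceding results with $g=f$. If all pairs of maximal germs are trivial, then every maximal germ is proportional to $z_1$ or to $z_1^*$, and there are at most two classes.
By the proof of Theorem~\ref{thm:main}, Lemma~\ref{lemma:power}, and Section~\ref{sec:simple}, the only other possibility is that $f(z)=F(z^q)$, where $A_F$ is rational with a simple pole at infinity.
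In this case $\mu=q$, and it suffices to show that $F$ has at most two maximal germs.

Suppose that $\zeta_1,\zeta_2,\zeta_3$ are distinct maximal germs of $F$. Together with their reflections, they are algebraic functions of $s$, and so are meromorphic on a common compact Riemann surface.
By Lemma~\ref{lemma:germs}, $\zeta_1\zeta_1^*=\zeta_2\zeta_2^*=\zeta_3\zeta_3^*$. This product is not constant, so it has a pole. At that point, two of the $\zeta_l$ or two of the $\zeta_l^*$ are infinite.
Since $A_F$ and $A_F^*$ are injective near infinity, these two functions coincide, a contradiction. \hfill $\Box$

\section{Two examples}

In both examples, $z=x+\ii y$ and $r=|z|$.

\subsection{Small and large radii in Theorem~\ref{thm:main1}}

Let
\[
f(z)=e^{z^2/2}, \qquad g(z)=(1-z)e^z, \qquad h(z)=e^{z^2/2+\ii z-1/4}.
\]
Neither $g$ nor $h$ is equivalent to $f$, since $g$ has a zero and $|h(0)|\ne 1$. We have $\log M_f(r)=\frac12 r^2$. Next,
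\[
\log|g(z)|=\tfrac12\log(1-2x+r^2)+x\le\tfrac12 r^2,
\]
with equality when $2x=r^2$. So $M_g(r)=M_f(r)$ for $r\le 2$. In particular, the assumption on $f'/f$ in Theorem~\ref{thm:main} cannot be dropped. Finally,
\[
\log|h(z)|=\tfrac12 r^2-\bigl(y+\tfrac12\bigr)^2,
\]
so $M_h(r)=M_f(r)$ for $r\ge\frac12$.

\subsection{Polynomials with multiple zeroes}

Let
\[
f(z)=(1+z^2)^2, \qquad g(z)=(1+\sqrt3\,z)\Bigl(1-\frac{z}{\sqrt3}\Bigr)^3.
\]
By the inequality between the arithmetic and geometric means,
\[
|g(z)|^2=\bigl(1+2\sqrt3\,x+3r^2\bigr)\Bigl(1-\frac{2x}{\sqrt3}+\frac{r^2}3\Bigr)^3\le(1+r^2)^4,
\]
with equality when $x=-r^2/\sqrt3$. Hence $M_g(r)=(1+r^2)^2=M_f(r)$ for $r\le\sqrt3$, although $f$ and $g$ are not equivalent.

So, once multiple zeroes are allowed, two polynomials of the same degree can have a non-trivial pair of maximal germs.
The identity $z_1z_1^*=z_2z_2^*$ at the origin is therefore not enough, by itself, to settle the remaining case of Blumenthal's conjecture.

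\end{document}
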